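\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\ii}{\mathrm{i}}

\begin{document}
\title[Centered co-circular central configurations]{Centered co-circular central configurations of the Newtonian $n$-body problem are regular polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider central configurations of the $n$-body problem with potential $U_\alpha=\sum m_jm_k r_{jk}^{-\alpha}$ in which the bodies lie on a circle centered at their center of mass. We prove that for every $n\geq3$ and every $0<\alpha\leq1$ the only such configuration is the regular $n$-gon with equal masses. The case $\alpha=1$ answers Chenciner's question for the Newtonian problem with any number of bodies. By a different argument we obtain the same conclusion for every $n\ge3$ when $\alpha$ exceeds an absolute constant.
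\end{abstract}
\maketitle

\section{Introduction and the Main Results}\label{intro}

Let $n$ bodies with masses $m_k>0$ and distinct positions $x_k\in\mathbb{R}^3$ move according to
$$m_k\ddot x_k=\frac{\partial U_\alpha}{\partial x_k},\qquad U_\alpha=\sum_{j<k}\frac{m_jm_k}{|x_j-x_k|^\alpha},$$
where $\alpha>0$. Newtonian gravitation corresponds to $\alpha=1$. Write $c$ for the center of mass.

\begin{definition}
The bodies form a \emph{central configuration} (CC) if, for some $\lambda\in\mathbb{R}$,
\begin{equation}\label{cc}
\sum_{j\neq k}\frac{m_j(x_j-x_k)}{|x_j-x_k|^{\alpha+2}}=-\lambda(x_k-c),\qquad k=1,\dots,n.
\end{equation}
A CC is \emph{centered co-circular} if all the bodies lie on one circle with center $c$.
\end{definition}

Every planar CC generates a solution that rotates rigidly about $c$. The centered co-circular ones are those for which all the bodies then travel along the same curve. Equal masses at the vertices of a regular polygon give an example, and any other example would be a choreography with unequal masses or unequal time spacings. This led Chenciner \cite{Che} to the following question, which is Problem 12 in the list of Albouy, Cabral and Santos \cite{ACS}.

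\begin{center}
\emph{Must a centered co-circular central configuration be\\ a regular polygon with equal masses?}
\end{center}

In the Newtonian case, Hampton \cite{Ham05} gave a positive answer for $n=4$, and Llibre and Valls \cite{LV} treated $n=5$. Cors, Hall and Roberts \cite{CHR} showed that, for any $\alpha>0$, given masses in a given cyclic order admit at most one such configuration. They also settled the logarithmic (vortex) case for all $n$. Wang \cite{Wang} obtained a positive answer for $n=3,4$ and all $\alpha>0$, and also whenever
\begin{equation}\label{wang}
\frac1n\sum_{j=1}^{n-1}\csc^\alpha\frac{j\pi}{n}\leq1+\frac\alpha4 .
\end{equation}
For each fixed $\alpha>0$ this condition holds for only finitely many $n$, and for $\alpha=1$ it means $n\leq6$.

The results known for arbitrary $n$ restrict the masses. Hampton \cite{Ham16} proved local uniqueness near equal masses, and Corbera and Valls \cite{CV} excluded the case where all masses but one are equal. Tang and Zhu \cite{TZ1,TZ2} excluded two exceptional masses, masses taking exactly two values, and most arrangements of three exceptional masses. The general statement is still quoted as a conjecture in the recent paper \cite{GM}. Our main result is

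\begin{theorem}\label{main1}
Let $0<\alpha\leq1$ and $n\geq3$. Every centered co-circular central configuration of $n$ positive masses for the potential $U_\alpha$ is a regular $n$-gon with equal masses.
\end{theorem}

\begin{corollary}
Chenciner's question has a positive answer in the Newtonian $n$-body problem for every $n\geq3$.
\end{corollary}

We also treat large exponents, uniformly in the number of bodies.

\begin{theorem}\label{main2}
There is an absolute constant $\alpha_0$ such that the conclusion of Theorem \ref{main1} holds for all $\alpha\geq\alpha_0$ and all $n\geq3$.
\end{theorem}

We do not compute $\alpha_0$, and we do not settle the range $1<\alpha<\alpha_0$. In that range the results of \cite{Wang} cover $n=3,4$ and, through \eqref{wang}, some exponents for $n=5,6$.

The proofs in \cite{Wang,TZ1,TZ2} compare values of the potential after permuting the masses. The proof of Theorem \ref{main1} is instead a maximum principle. We choose two adjacent bodies for which the ratio of their angular gap to the smaller of their masses is largest. Three of the CC equations at these two bodies then force the whole configuration to be regular. To compare sums, we write the potential as a superposition of exponentials, a device familiar from one-dimensional models with long-range forces (see, for example, \cite{GLL}).

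In Section \ref{sec2} we recall the equations and derive an identity for adjacent bodies. Section \ref{sec3} contains the comparison lemmas. Theorem \ref{main1} is proved in Section \ref{sec4} and Theorem \ref{main2} in Section \ref{sec5}.

\section{Equations for centered co-circular central configurations}\label{sec2}

Take the circle to be the unit circle in $\mathbb{C}$, with bodies at $q_j=e^{\ii\theta_j}$. We label them in cyclic order by all integers, so that
$$\theta_j<\theta_{j+1},\qquad \theta_{j+n}=\theta_j+2\pi,\qquad m_{j+n}=m_j .$$
The numbers $g_j=\theta_{j+1}-\theta_j$ are the \emph{gaps}. Since $n\geq3$ and the center of mass is the origin, the bodies do not lie in a closed half circle. Hence $g_j<\pi$ for all $j$. For $0<t<2\pi$ put
$$r(t)=2\sin\frac t2,\qquad W(t)=r(t)^{-\alpha}.$$
The function $W$ is convex, $W(2\pi-t)=W(t)$, and $W'(t)=-\alpha r(t)^{-\alpha-2}\sin t$.

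Divide \eqref{cc} by $q_k$ and use $e^{\ii t}-1=-r(t)^2/2+\ii\sin t$. With $\Lambda=2\lambda$, the real and imaginary parts give the equations of \cite{CHR}: for every $k$,
\begin{align}
\sum_{j=k+1}^{k+n-1}m_jW(\theta_j-\theta_k)&=\Lambda,\label{rad}\\
\sum_{j=k+1}^{k+n-1}m_jW'(\theta_j-\theta_k)&=0.\label{tan}
\end{align}
We are free to rotate or reflect the configuration, to shift the labels, and to multiply all masses and $\Lambda$ by a positive constant.

\begin{lemma}\label{identity}
Consider a centered co-circular CC with $\theta_0=0$ and $\theta_1=g$. For $0\le x\le g$ let $\phi(x)=\sum_{j=2}^{n-1}m_jW(\theta_j-x)$. Then
\begin{equation}\label{id}
\phi(0)-\phi(g)+g\phi'(g)=(m_0-m_1)W(g)-m_0\,gW'(g).
\end{equation}
\end{lemma}

\begin{proof}
Equation \eqref{rad} for $k=0$ and $k=1$ gives $\phi(0)+m_1W(g)=\phi(g)+m_0W(g)$. Equation \eqref{tan} for $k=1$ gives $\phi'(g)=-m_0W'(g)$.
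\end{proof}

\begin{corollary}\label{ratio}
In a centered co-circular CC, $m_{j\pm1}\leq(1+\alpha)m_j$ for all $j$.
\end{corollary}

\begin{proof}
The left side of \eqref{id} is nonnegative because $\phi$ is convex. Also $-gW'(g)/W(g)=\alpha\frac g2\cot\frac g2\leq\alpha$. Thus $m_1\leq(1+\alpha)m_0$, and the other cases follow by relabeling and reflection.
\end{proof}

\section{Comparison with equally spaced masses}\label{sec3}

We use the functions
$$B(z)=\frac{z}{e^z-1},\qquad \kappa(z)=1-e^z+ze^z=\int_0^z te^t\,dt ,$$
with $B(0)=1$. Clearly $\kappa(z)>0$ for $z\neq0$, and $\kappa(z)\geq\kappa(-z)$ for $z\geq0$. Moreover
\begin{equation}\label{B}
B(-z)=e^zB(z)=B(z)+z,\qquad B'(z)=-\frac{\kappa(z)}{(e^z-1)^2}<0 .
\end{equation}
Since $B(z)+\frac z2=\frac z2\coth\frac z2$ is even and convex, $B''$ is even and nonnegative.

For real $s\neq0$ and $m>0$ define
$$\Phi_s(m)=\frac{m}{e^{sm}-1}=\frac{B(sm)}{s},\qquad \Psi_s(m)=\Phi_s(m)+m=e^{sm}\Phi_s(m)=-\Phi_{-s}(m).$$
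When $s>0$, $\Phi_s(m)=\sum_{j\ge1}me^{-sjm}$ is the exponential potential of a row of masses $m$ with spacing $m$. By \eqref{B}, for either sign of $s$, the function $\Phi_s$ is strictly decreasing in $m$ and $\Psi_s$ is strictly increasing in $m$.

\begin{lemma}\label{telescope}
Suppose that $\theta_0=0$ and $g_j\leq\min(m_j,m_{j+1})$ for $1\leq j\leq n-1$. Then for every real $s\neq0$,
$$\sum_{j=2}^{n-1}m_je^{-s\theta_j}\geq\Phi_s(m_1)e^{-s\theta_1}-\Psi_s(m_0)e^{-2\pi s}.$$
The inequality is strict unless $g_j=m_j=m_{j+1}$ for all $1\leq j\leq n-1$.
\end{lemma}

\begin{proof}
By monotonicity,
$$e^{-sg_j}\Psi_s(m_{j+1})\geq e^{-sg_j}\Psi_s(g_j)=\Phi_s(g_j)\geq\Phi_s(m_j),$$
with equality throughout only if $g_j=m_j=m_{j+1}$. Hence
$$\sum_{j=1}^{n-1}\Big(\Psi_s(m_{j+1})e^{-s\theta_{j+1}}-\Phi_s(m_j)e^{-s\theta_j}\Big)\geq0 .$$
Since $\Psi_s(m)-\Phi_s(m)=m$, $m_n=m_0$ and $\theta_n=2\pi$, this is the stated inequality.
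\end{proof}

To pass from exponentials to $W$ we use the classical integral \cite[(5.13.2)]{DLMF}
$$\frac1{2\pi}\int_{\mathbb{R}}|\Gamma(a+\ii s)|^2e^{(2b-\pi)s}\,ds=\frac{\Gamma(2a)}{(2\sin b)^{2a}},\qquad a>0,\ 0<b<\pi .$$
Taking $a=\alpha/2$ and $b=\pi-t/2$, we get
\begin{equation}\label{laplace}
W(t)=\int_{\mathbb{R}}e^{-st}\sigma(s)\,ds\quad(0<t<2\pi),\qquad \sigma(s)=\frac{e^{\pi s}\,|\Gamma(\frac\alpha2+\ii s)|^2}{2\pi\,\Gamma(\alpha)}.
\end{equation}
The weight $\sigma$ is positive and smooth, and
\begin{equation}\label{sym}
\sigma(-s)=e^{-2\pi s}\sigma(s).
\end{equation}
In the Newtonian case it is simply $\sigma(s)=1/(1+e^{-2\pi s})$.

\begin{lemma}\label{omega}
If $0<\alpha\leq1$, then $\omega(s)=\sigma(s)+\sigma(-s)$ is nonincreasing on $[0,\infty)$.
\end{lemma}

\begin{proof}
The function $\omega$ is a constant multiple of $\cosh(\pi s)|\Gamma(\frac\alpha2+\ii s)|^2$. The product formulas for these two factors (see \cite[(5.8.3)]{DLMF} for the second) give
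$$\omega(s)=\omega(0)\prod_{l=0}^\infty\frac{1+s^2/(l+\frac12)^2}{1+s^2/(l+\frac\alpha2)^2}.$$
Each factor is nonincreasing in $s\geq0$ when $\alpha\leq1$.
\end{proof}

In particular, for $\alpha\le1$ the weight $\sigma$ is bounded, and it is $O(e^{-2\pi|s|})$ as $s\to-\infty$. Together with $\kappa(z)=O(z^2)$ at $z=0$, this justifies the convergence of the integrals below and the differentiations under the integral sign.

\begin{lemma}\label{H}
Let $0<\alpha\leq1$ and $0<g\leq\pi$. The function
$$H(b)=bW(g)+\int_{\mathbb{R}}\kappa(sg)\,\Phi_s(b)\,e^{-sg}\sigma(s)\,ds$$
is strictly increasing on $[g,\infty)$.
\end{lemma}

\begin{proof}
We show that $H''\geq0$ and $H'(g)>0$. We have $\partial_b\Phi_s(b)=B'(sb)$. Using \eqref{sym} and the evenness of $B''$, we find
$$H''(b)=\int_0^\infty sB''(sb)\Big[\kappa(sg)e^{-sg}-\kappa(-sg)e^{-s(2\pi-g)}\Big]\sigma(s)\,ds .$$
The bracket is nonnegative because $\kappa(sg)\geq\kappa(-sg)\ge0$ and $g\leq\pi$. Thus $H''\ge0$.

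Next let $E(z)=z^2/(e^z-1)$. From \eqref{B} and $\kappa(z)/(e^z-1)=B(-z)-1$ we obtain
$$\big[1+\kappa(z)B'(z)\big]e^{-z}=\big[1-(B(-z)-1)^2\big]e^{-z}=B(z)\big(2-B(-z)\big)=E'(z).$$
Therefore, by \eqref{laplace}, $H'(g)=\int_{\mathbb{R}}E'(sg)\sigma(s)\,ds$. The identity $E(-z)=-E(z)-z^2$ gives $E'(-z)=E'(z)+2z$, so
\begin{align}
H'(g)&=\int_0^\infty E'(sg)\,\omega(s)\,ds+2g\int_0^\infty s\,\sigma(-s)\,ds\notag\\
&=-\frac1g\int_0^\infty E(sg)\,\omega'(s)\,ds+2g\int_0^\infty s\,\sigma(-s)\,ds .\label{Hprime}
\end{align}
In the integration by parts we used $E(0)=E(+\infty)=0$. Since $E\geq0$ on $[0,\infty)$, the first term of \eqref{Hprime} is nonnegative by Lemma \ref{omega}. The second term is positive.
\end{proof}

\begin{remark}
For $\alpha=1$ we have $\omega\equiv1$ and $H'(g)=g/24$. For $\alpha>1$ the function $\omega$ is increasing, and \eqref{Hprime} is negative for small $g$. So the Newtonian exponent is exactly the last one for which Lemma \ref{H} holds.
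\end{remark}

\section{Proof of Theorem \ref{main1}}\label{sec4}

Consider a centered co-circular CC with $0<\alpha\leq1$. Multiply the masses by a constant so that
$$\max_j\frac{g_j}{\min(m_j,m_{j+1})}=1 .$$
After relabeling, rotating and possibly reflecting, we may assume that the maximum is attained at $j=0$, that $m_0\leq m_1$, and that $\theta_0=0$. Writing $g=g_0$ and $b=m_1$, we have
$$m_0=g\leq b,\qquad g<\pi,\qquad g_j\leq\min(m_j,m_{j+1})\ \text{ for all } j .$$

Suppose that the configuration is not a regular $n$-gon with equal masses. Then the inequality of Lemma \ref{telescope} is strict for every $s\neq0$. Indeed, otherwise $g_1,\dots,g_{n-1}$ and $m_1,\dots,m_n$ would all equal $m_n=m_0=g_0$.

Put $N(s)=\sum_{j=2}^{n-1}m_je^{-s\theta_j}$. By \eqref{laplace}, the function in Lemma \ref{identity} is $\phi(x)=\int_{\mathbb{R}}e^{sx}N(s)\sigma(s)\,ds$. Hence \eqref{id} reads
\begin{equation}\label{start}
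(g-b)W(g)-g^2W'(g)=\int_{\mathbb{R}}\kappa(sg)N(s)\sigma(s)\,ds .
\end{equation}
Since $\kappa(sg)\sigma(s)>0$ for $s\neq0$, Lemma \ref{telescope} shows that the right side of \eqref{start} is strictly greater than $I_1+I_2$, where
\begin{align*}
I_1&=\int_{\mathbb{R}}\kappa(sg)\Phi_s(b)e^{-sg}\sigma(s)\,ds=H(b)-bW(g),\\
I_2&=-\int_{\mathbb{R}}\kappa(sg)\Psi_s(g)e^{-2\pi s}\sigma(s)\,ds=\int_{\mathbb{R}}\kappa(-sg)\Phi_s(g)\sigma(s)\,ds .
\end{align*}
The last equality follows from \eqref{sym}, the substitution $s\mapsto-s$, and $\Psi_{-s}=-\Phi_s$.

Now $\kappa(z)e^{-z}+\kappa(-z)=z(1-e^{-z})$, and $\Phi_s(g)=g/(e^{sg}-1)$. Consequently
$$\big(H(g)-gW(g)\big)+I_2=g^2\int_{\mathbb{R}}se^{-sg}\sigma(s)\,ds=-g^2W'(g).$$
Combining these relations, we get
$$(g-b)W(g)-g^2W'(g)>H(b)-H(g)+(g-b)W(g)-g^2W'(g).$$
Thus $H(b)<H(g)$. Since $b\geq g$, this contradicts Lemma \ref{H}, and Theorem \ref{main1} is proved. \qed

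\section{Proof of Theorem \ref{main2}}\label{sec5}

For $n=3,4$ the conclusion holds for every $\alpha>0$ by \cite[Section 3]{Wang}, so let $n\geq5$. Throughout this section $\alpha$ is large. The letter $C$ denotes absolute constants, and $o(1)$ denotes a quantity bounded in absolute value by a function of $\alpha$ alone that tends to $0$ as $\alpha\to\infty$. In particular, all estimates are uniform in $n$.

Consider a centered co-circular CC, normalized by $\max_jm_j=1$, and put $\ell=\Lambda^{-1/\alpha}$. Let $\tau(t)=2\tan\frac t2$, and define $F=W/\tau$ on $(0,\pi)$ and $F=0$ on $[\pi,2\pi)$. Then $F$ is continuous and $-W'(t)=\alpha\big(F(t)-F(2\pi-t)\big)$. Also
\begin{equation}\label{bounds}
F\leq W/r,\qquad |W'|\leq\alpha W/r,\qquad |F'|\leq(\alpha+1)W/r^2\quad(t\ne\pi).
\end{equation}
The sum
$$P=\sum_{i\leq k<j<i+n}m_im_jF(\theta_j-\theta_i),$$
taken over $i$ and $j$, does not depend on $k$. Indeed, its values at $k$ and $k-1$ differ by $-m_k/\alpha$ times the left side of \eqref{tan}. We separate the terms coming from adjacent bodies:
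\begin{equation}\label{split}
\Lambda=m_{k-1}W(g_{k-1})+m_{k+1}W(g_k)+R_k,\qquad P=m_km_{k+1}F(g_k)+Q_k .
\end{equation}

We first show that the configuration is nearly regular.

\begin{lemma}\label{apriori}
We have $\ell<1.2$ and $P\geq\Lambda/(3\ell)$. Moreover, for every $k$,
$$m_k=1+o(1),\qquad r(g_k)=(1+o(1))\ell,\qquad R_k=o(1)\Lambda,\qquad Q_k=o(1)P .$$
\end{lemma}

\begin{proof}
From $m_jW(g_j)\leq\Lambda$ we get
\begin{equation}\label{sep}
g_j\geq r(g_j)\geq\ell\,m_j^{1/\alpha}\geq\ell\,m_j .
\end{equation}
So an arc of length $L$ carries mass at most $1+L/\ell$.

Call body $k$ \emph{heavy} if $m_k\geq1/(2+2\alpha)$, and fix a heavy body $k$. By Corollary \ref{ratio} and \eqref{sep}, $r(g_j)\geq(1-o(1))\ell$ for $|j-k|\leq2$. Let $\gamma$ be the smallest of these five gaps. Since $n\geq5$, we have $\gamma\leq2\pi/5$. As $2\sin\frac\pi5<1.18$ and $2\cos\frac\pi5>1.61$, it follows that
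$$\ell<1.2,\qquad r(2\gamma)=2\cos\tfrac\gamma2\;r(\gamma)\geq1.6\,\ell .$$

Each nonzero term of $R_k$ or $Q_k$ involves an angle in $[2\gamma,2\pi-2\gamma]$, and hence a chord of length at least $1.6\,\ell$. For $\nu=0,1,2,\dots$, group the terms whose chord lies in $[1.6\cdot2^\nu\ell,\ 1.6\cdot2^{\nu+1}\ell)$. The bodies in one group lie within angular distance $C2^\nu\ell$ of body $k$, so their total mass is at most $C2^\nu$. Summing over $\nu$ and using \eqref{bounds}, we obtain
$$R_k\leq\varepsilon\Lambda,\qquad Q_k\leq\varepsilon\Lambda/\ell,\qquad\text{where }\varepsilon=C\,(1.6)^{-\alpha}.$$
In the same way, the bodies not adjacent to $k$ contribute at most $\alpha\varepsilon\Lambda/\ell$ in absolute value to \eqref{tan}. Thus $x=m_{k+1}W(g_k)/\Lambda$ and $y=m_{k-1}W(g_{k-1})/\Lambda$ satisfy
\begin{equation}\label{xy}
|x+y-1|\leq\varepsilon,\qquad \Big|\frac{x\ell}{\tau(g_k)}-\frac{y\ell}{\tau(g_{k-1})}\Big|\leq\varepsilon .
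\end{equation}

One of $x,y$ is at least $1/3$. Say it is $x$; the other case is symmetric. Then $r(g_k)\leq3^{1/\alpha}\ell$, so $r(g_k)=(1+o(1))\ell$ and
$$\tau(g_k)=(1+o(1))\tau_0,\qquad \tau_0=\ell\,(1-\ell^2/4)^{-1/2}\in[\ell,\,1.25\,\ell].$$
Since $\tau(g_{k-1})\geq r(g_{k-1})\geq(1-o(1))\ell$, the second inequality in \eqref{xy} gives $y\geq1/4$. Hence the same estimates hold for $g_{k-1}$, and then \eqref{xy} yields $x,y=\frac12+o(1)$. Because $\varepsilon/m_k=o(1)$, we conclude that
\begin{equation}\label{P}
P=\frac{m_kx\Lambda}{\tau(g_k)}+Q_k=(1+o(1))\frac{m_k\Lambda}{2\tau_0}.
\end{equation}

A body of mass $1$ is heavy, and $P$ does not depend on $k$. So \eqref{P} shows that $P\geq\Lambda/(3\ell)$ and that every heavy body has mass $1+o(1)\geq\frac12$. By Corollary \ref{ratio}, the neighbors of a heavy body are then heavy. Therefore all bodies are heavy, and the estimates above hold for all $k$.
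\end{proof}

Let $g_*$ and $g^*$ be the smallest and largest gaps, and set
$$A=\log\frac{\max_j m_j}{\min_j m_j},\qquad D=\log\frac{g^*}{g_*}.$$
By Lemma \ref{apriori}, all gaps equal $(1+o(1))2\pi/n$, and
$$(1-o(1))\ell\leq g_*\leq2\pi/5,\qquad g^*\leq\min(2\ell,\pi/2).$$

\begin{lemma}\label{osc}
As $k$ varies, the oscillations of $\log(\Lambda-R_k)$ and $\log(P-Q_k)$ are $o(1)(A+D)$.
\end{lemma}

\begin{proof}
Each term of $R_k$ has the form $m_{k\pm p}W(t)$, where $t$ is a sum of $p$ consecutive gaps and $2\leq p\leq n/2$. Each term of $Q_k$ has the form $m_im_{i+p}F(t)$, where again $t$ is a sum of $p\geq2$ consecutive gaps. In either sum there are at most $p$ terms for each $p$.

Match the terms for $k$ with those for $l$ by shifting the indices. In a matched pair the mass factors are at most $1$ and differ by at most $2A$. Both angles lie in $[pg_*,pg^*]$, an interval of length at most $2p\ell D$.

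Only angles $t\leq1.1\pi$ matter, since $ng^*/2\leq1.1\pi$ and $F$ vanishes beyond $\pi$. For $pg_*\leq t\leq1.1\pi$ we have $r(t)\geq r(2g_*)\geq1.6\,\ell$. By concavity of $r$ we also have $r(t)\geq0.57\,t\geq p\ell/2$. Hence \eqref{bounds} gives
$$\frac{|R_k-R_l|+\ell\,|Q_k-Q_l|}{\Lambda}\leq C\alpha(A+D)\sum_{p\geq2}p^2\max(1.6,\,p/2)^{-\alpha}=o(1)(A+D).$$
The claim follows because $\Lambda-R_k\geq\Lambda/2$ and $P-Q_k\geq\Lambda/(4\ell)$ by Lemma \ref{apriori}.
\end{proof}

We can now finish the proof. For $0<t\leq\pi/2$,
$$-\frac{d\log F}{d\log t}=\frac{\alpha t}{\tau(t)}+\frac{t}{\sin t}\geq\frac\alpha2,\qquad 0<\frac{d\log\tau}{d\log t}=\frac t{\sin t}\leq2 .$$
Take logarithms in $m_km_{k+1}F(g_k)=P-Q_k$ and compare the largest gap with the smallest. Lemma \ref{osc} gives
$$\frac\alpha2\,D\leq2A+o(1)(A+D).$$
Next, \eqref{split} and $W=\tau F$ on $(0,\pi)$ give
$$m_k(\Lambda-R_k)=(P-Q_{k-1})\,\tau(g_{k-1})+(P-Q_k)\,\tau(g_k).$$
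Comparing the largest mass with the smallest, we get
$$A\leq2D+o(1)(A+D).$$
The two inequalities together imply $A+D\leq o(1)(A+D)$. So $A=D=0$ once $\alpha$ exceeds an absolute constant. All masses and all gaps are then equal, which proves Theorem \ref{main2}. \qed

\end{document}
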